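\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Hilbert's twenty-first problem for reductive groups]{\large{\textbf{HILBERT'S TWENTY-FIRST PROBLEM FOR REDUCTIVE GROUPS}}}
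\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} For any connected complex reductive group $G$, we characterize the monodromy representations of irreducible Fuchsian systems with structure group $G$. It follows that every completely reducible representation comes from a Fuchsian system. We also find all groups, and all numbers of singular points, for which Hilbert's problem is always solvable, and we treat symplectic and orthogonal bundles on curves of any genus. The systems are constructed by Hecke modifications at a single point.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}

Let $G$ be a connected reductive group over $\BC$, with Lie algebra $\fg$. Fix a non-empty set $D = \{p_1,\dots,p_n\} \subset \BP^1$. A \textbf{Fuchsian system} is a connection on the trivial $G$--bundle over $\BP^1$ with at most logarithmic poles, all lying in $D$. If $\infty \notin D$, it is an equation:
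\begin{equation}
\label{eqn:fuchs}
\frac {dY}{dz} \, Y^{-1} = \sum_{j=1}^n \frac {A_j}{z-p_j}, \qquad A_j \in \fg, \qquad \sum_{j=1}^n A_j = 0
\end{equation}
We call the system \textbf{irreducible} if no proper parabolic subalgebra contains all the $A_j$. The monodromy of \eqref{eqn:fuchs} is a conjugacy class of homomorphisms:
$$
\rho : \pi_1(\BP^1 \setminus D) \longrightarrow G
$$
and a homomorphism which arises in this way will be called \textbf{Fuchsian}. We write $g_1,\dots,g_n$ for the images of standard loops around the points of $D$, so $g_1 \cdots g_n = 1$. \\

\noindent Hilbert's twenty-first problem asks which $\rho$ are Fuchsian, and it has been studied mostly for $G = GL_r$. In that case, $\rho$ is Fuchsian if some $g_j$ is diagonalizable (Plemelj \cite{Pl}), if $r=2$ (Dekkers \cite{Dek}), or if $\rho$ is irreducible (Bolibruch \cite{Bo2} and Kostov \cite{Ko}). Bolibruch also showed that the answer is positive for $r=n=3$ and negative in general (\cite{Bo1}, \cite{AB}). For other groups, the local theory was developed by Babbitt--Varadarajan \cite{BV} and Boalch \cite{Boa}, but we know of no corresponding global results. One cannot obtain them by embedding $G$ in $GL_r$, since the residues produced by the theorems above need not lie in $\fg$. \\

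\noindent Our answer is phrased in terms of Hilbert--Mumford weights. Let $\xi \in \fg$ be a real cocharacter, that is, an element of $X_*(T) \otimes \BR$ for some maximal torus $T$. Let $P(\xi)$ be the parabolic subgroup whose Lie algebra is the sum of the non-negative eigenspaces of $\ad \xi$. Given any parabolic subgroup $P$, decompose a generator of the line $\wedge^{\dim P} \fp \subset \wedge^{\dim P} \fg$ into eigenvectors of $\xi$, and set:
$$
\wt(P,\xi) = \text{the smallest eigenvalue that occurs}
$$

\begin{definition}
\label{def:stabilizable}
The homomorphism $\rho$ is \textbf{stabilizable} if there exist cocharacters $\lambda_1,\dots,\lambda_n$ of $G$ such that $g_j \in P(\lambda_j)$ for all $j$, and:
\begin{equation}
\label{eqn:stabilizable}
\sum_{j=1}^n \wt(P,\lambda_j) < 0
\end{equation}
for every parabolic subgroup $P \neq G$ which contains the image of $\rho$.
\end{definition}

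\noindent This condition involves only the elements $g_j$, and not the position of the points $p_j$. For $GL_r$, it says that $\rho$ underlies a stable filtered local system in the sense of Simpson \cite{Si}. We will prove the following criterion.

\begin{theorem}
\label{thm:main}
A homomorphism $\rho$ is the monodromy of an irreducible Fuchsian system if and only if it is stabilizable.
\end{theorem}

\begin{corollary}
\label{cor:main}
If the Zariski closure of the image of $\rho$ is reductive, or if some $g_j$ is semisimple, then $\rho$ is Fuchsian.
\end{corollary}

\noindent In particular, every point of the $G$--character variety comes from a Fuchsian system. There is no topological obstruction, and the $g_j$ are not required to lie in the image of the exponential map. Next, we decide when all $\rho$ are Fuchsian.

\begin{theorem}
\label{thm:all}
Let $n \geq 2$. Every $\rho$ is Fuchsian if and only if the center of $G$ is connected and each simple factor of $\fg$ has type $A_\ell$, with $(\ell-1)(n-2) \leq 1$.
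\end{theorem}

\noindent For $n=2$, this is the known description of the groups whose exponential map is surjective (see \cite{La}, \cite{Dj}). If we assume that each $g_j$ has a logarithm, the list changes, and it distinguishes $Sp_4$ from $SO_5$.

\begin{theorem}
\label{thm:exp}
Let $n \geq 2$, and suppose that $\fg$ is simple of rank $\ell$. Every $\rho$ with $g_1,\dots,g_n \in \exp(\fg)$ is Fuchsian if and only if:
\begin{equation}
\label{eqn:range}
(\ell-1)(n-2) \leq 1 \qquad \text{and} \qquad (G,n) \neq (SO_5,3)
\end{equation}
Outside this range, there are counterexamples with all $g_j$ regular unipotent.
\end{theorem}

\noindent On a curve of higher genus, one asks for a semistable bundle instead of a trivial one. Definition \ref{def:stabilizable} still makes sense, and it is satisfied by every \textbf{irreducible} $\rho$, by which we mean that the image lies in no proper parabolic subgroup.

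\begin{theorem}
\label{thm:genus}
Let $C$ be a compact Riemann surface and $D \subset C$ a non-empty finite set. Let $G$ be $Sp_r$, or $SO_r$ with $r \geq 3$. If $\rho : \pi_1(C \setminus D) \rightarrow G$ is stabilizable, or if some $g_j$ is semisimple, then $\rho$ is the monodromy of a connection with logarithmic poles along $D$ on a semistable $G$--bundle.
\end{theorem}

\noindent The analogous result for irreducible representations in $GL_r$ is due to Esnault--Viehweg \cite{EV}, and it fails for general reducible ones (\cite{EH}). Biswas--Heu--Hurtubise \cite{BHH} obtain stable bundles for any reductive $G$ in genus at least 2, but only after deforming the pointed curve. We do not know whether Theorem \ref{thm:genus} holds for spin groups or exceptional groups. \\

\noindent Our proof of Theorem \ref{thm:main} follows Bolibruch's strategy for $GL_r$: one moves the exponents far apart, bounds the splitting type of the resulting bundle, and corrects it by a bounded modification. His stability criterion (\cite{Bo4}, see also \cite{BMM}, \cite{Vy}) is the $GL_r$ antecedent of that Theorem. Proposition \ref{prop:hecke} extends his permutation lemma (\cite{AB}), which Corel--Compoint \cite{CC} studied in terms of buildings. Proposition \ref{prop:rigid} extends the mechanism of his counterexamples. Proposition \ref{prop:selfdual} is a self-dual version of an argument of Gabber that appears in \cite{EV}. \\

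\noindent Section \ref{sec:hecke} contains the results on modifications, and Section \ref{sec:existence} uses them to prove Theorem \ref{thm:main}, along with a Birkhoff standard form for irreducible $G$--connections. Theorems \ref{thm:all} and \ref{thm:exp} occupy Sections \ref{sec:obstructions} and \ref{sec:small}, and Theorem \ref{thm:genus} is proved in Section \ref{sec:genus}.

\subsection{}
\label{sub:not}

Given a maximal torus and a Borel subgroup $T \subset B$, we write $U$ for the unipotent radical of $B$, $\fn$ for its Lie algebra, $U^-$ for the opposite group and $W$ for the Weyl group. We identify $\ft = X_*(T) \otimes \BC$, which defines the real part of any $S \in \ft$. Set $\|\xi\| = \sum_{\alpha} |\alpha(\xi)|$, where the sum runs over all roots. This seminorm bounds the eigenvalues of $\xi$ on the exterior algebra of $\fg$, so:
\begin{equation}
\label{eqn:lipschitz}
|\wt(P,\xi+\xi') - \wt(P,\xi)| \leq \|\xi'\|
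\end{equation}
for all $P$ and all $\xi,\xi' \in X_*(T) \otimes \BR$. Moreover, $\wt(P,\xi)$ does not change if $\xi$ is conjugated by an element of $P(\xi)$, because it only depends on the decreasing filtration that $\xi$ defines. \\

\noindent We will use three facts about regular elements (\cite{Kos}, \cite{St}). A regular unipotent element lies in a unique Borel subgroup. Its centralizer is the product of the center and a unipotent group. Finally, if the $f_\alpha$ are root vectors for the negatives of the simple roots, then every element of $\fb + \sum_\alpha \BC^* f_\alpha$ is regular.

\subsection{}

All bundles are holomorphic. In a local trivialization, a connection is written $\nabla = d-\omega$, so flat sections satisfy $dY \, Y^{-1} = \omega$, and ``residue'' refers to the residue of $\omega$. With this convention, the degree of a line bundle with a logarithmic connection is the sum of the residues. \\

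\noindent Let $t$ be the coordinate on $\BP^1$. By Grothendieck's theorem \cite{Gr}, any $G$--bundle $E$ on $\BP^1$ has sections $\sigma_0$ over $\BP^1 \setminus \infty$ and $\sigma_\infty$ over $\BP^1 \setminus 0$ such that:
\begin{equation}
\label{eqn:type}
\sigma_\infty = \sigma_0 \, t^\mu
\end{equation}
for a unique dominant $\mu \in X_*(T)$, called the \textbf{type} of $E$. These sections define a reduction of $E$ to $T$, for which the line bundle associated to a character $\chi$ is $\CO(\chi(\mu))$.

\section{Logarithmic connections and Hecke modifications}
\label{sec:hecke}

\subsection{}
\label{sub:exponents}

Let $g = su$ be the Jordan decomposition of an element of $G$, and write $u = \exp(2\pi i N)$ with $N$ nilpotent. An \textbf{exponent} of $g$ is a semisimple element $S \in \fg$ such that:
$$
\exp(2\pi i S) = s \qquad \text{and} \qquad N = \sum_{k \geq 0} N_k, \quad [S,N_k] = kN_k
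$$
The first condition already implies that $N$ is a sum of eigenvectors of $\ad S$ with integer eigenvalues, so the second one only concerns their signs. \\

\noindent Every $g$ has exponents. Indeed, choose $B \ni g$ and a maximal torus $T \subset B$ containing $s$, so that $N \in \fn$. The solutions $S \in \ft$ of $\exp(2\pi i S) = s$ form a coset of $X_*(T)$. Such an $S$ is an exponent if and only if:
\begin{equation}
\label{eqn:admissible}
\alpha(S) \geq 0 \quad \text{for every root } \alpha \text{ that occurs in } N
\end{equation}
In particular, this holds whenever $\re S$ is dominant. \\

\noindent Consider a flat $G$--bundle on a punctured disc with coordinate $t$, and a multivalued flat section $y$ which becomes $yg$ after one turn. For any exponent $S$ of $g$, the section:
\begin{equation}
\label{eqn:frame}
\sigma_S = y \, t^{-N} t^{-S}
\end{equation}
is single valued. We extend the bundle across the puncture by declaring $\sigma_S$ to be holomorphic. In this trivialization, the connection form is:
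\begin{equation}
\label{eqn:levelt}
\omega = \Big( S + \sum_{k \geq 0} N_k t^k \Big) \frac {dt}t
\end{equation}
which is logarithmic. Conversely, Levelt's normal form for reductive groups (\cite{BV}, see also \cite{Boa}) states that any germ of logarithmic connection is holomorphically gauge equivalent to \eqref{eqn:levelt}, with $S$ semisimple, $N_0$ nilpotent and $[S,N_k] = kN_k$. Hence every logarithmic extension is obtained from an exponent. \\

\noindent Now let $C$ be a compact Riemann surface and $\rho : \pi_1(C \setminus D) \rightarrow G$ a homomorphism. Given exponents $S_j$ of the elements $g_j$, we denote by:
$$
E(S_1,\dots,S_n)
$$
the resulting $G$--bundle on $C$. It carries a logarithmic connection with monodromy $\rho$.

\begin{definition}
A $G$--bundle $E$ on $C$ with a meromorphic connection is \textbf{stable} if $\deg \ad E_P < 0$ for every reduction $E_P$ to a proper parabolic subgroup that is preserved by the connection.
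\end{definition}

\noindent A reduction of the trivial bundle is a map $C \rightarrow G/P$. Its degree is non-positive, and is zero only when the map is constant. Therefore, a Fuchsian system is stable if and only if it is irreducible.

\begin{lemma}
\label{lem:degree}
The parabolic reductions of $E = E(S_1,\dots,S_n)$ preserved by the connection correspond to the parabolic subgroups $P$ containing the image of $\rho$, and:
\begin{equation}
\label{eqn:degree}
\deg \ad E_P = \sum_{j=1}^n \wt(P, \re S_j)
\end{equation}
\end{lemma}

\begin{proof} The correspondence is clear over $C \setminus D$. Let $v$ generate $\wedge^{\dim P} \fp$, and work near one puncture, with $g = s\exp(2\pi i N)$ and exponent $S$. Since $g \in P$, we have $Nv = 0$, and $v$ is an eigenvector of $s$. Thus the eigenvalues of $S$ occurring in $v$ differ by integers. Let $\kappa$ be the one with the smallest real part.

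In the trivialization \eqref{eqn:frame}, the flat section defined by $v$ is $t^S t^N v = t^S v$. This is $t^\kappa$ times a holomorphic section which does not vanish at $t=0$. As $G/P$ is closed in the projectivization of $\wedge^{\dim P} \fg$, the reduction extends across the puncture, and the connection on $\det \ad E_P$ has residue $\kappa$. Summing over $D$ and taking real parts gives \eqref{eqn:degree}.
\end{proof}

\subsection{}

Let $E$ be a $G$--bundle on $C$, and $\sigma$ a section of $E$ near a point $p$ with local coordinate $t$. For $\nu \in X_*(T)$, the \textbf{Hecke modification} $E_\nu$ is the bundle which agrees with $E$ away from $p$, and for which $\sigma t^{-\nu}$ is a holomorphic section at $p$. If we take $\sigma = \sigma_{S_1}$ with $S_1 \in \ft$, then \eqref{eqn:frame} shows that:
\begin{equation}
\label{eqn:shift}
E(S_1,S_2,\dots,S_n)_\nu = E(S_1+\nu,S_2,\dots,S_n)
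\end{equation}
as long as $S_1+\nu$ is an exponent. The point of the next result is that $\sigma$ is prescribed, and need have no relation to the splitting \eqref{eqn:type}.

\begin{proposition}
\label{prop:hecke}
Let $E$ be a $G$--bundle of type $\mu$ on $\BP^1$, and let $\sigma$ be any section of $E$ near $0$. Then $E_{-w\mu}$ is trivial for some $w \in W$.
\end{proposition}

\begin{proof} Write $\sigma = \sigma_0 \gamma$, where $\gamma$ is a holomorphic germ with values in $G$. By the Bruhat decomposition, $\gamma(0) \in B \dot w^{-1} (U \cap \dot w U^- \dot w^{-1})$ for a representative $\dot w$ of some $w \in W$. Thus $\gamma(0) \dot w$ lies in the open set $UTU^-$, and near $0$ we may factor:
$$
\gamma \dot w = x \, h \, v
$$
with $x,h,v$ holomorphic and valued in $U, T, U^-$, respectively. The section $\sigma t^{w\mu} \dot w = \sigma \dot w t^\mu$ of $E_{-w\mu}$ is holomorphic at $0$. By \eqref{eqn:type}, it equals:
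\begin{equation}
\label{eqn:factor}
\sigma_\infty \, (t^{-\mu} x t^\mu) \, h \, (t^{-\mu} v t^\mu)
\end{equation}
The last factor is holomorphic, because $\mu$ is dominant. The factor $t^{-\mu} x t^\mu$ is a meromorphic germ with values in $U$. Any such germ can be written as $x_- x_+$, with $x_- \in U(\BC[t^{-1}])$ and $x_+$ holomorphic: for a vector group one separates the polar part, and the general case follows by induction along a central series. Then \eqref{eqn:factor} shows that the section $\sigma_\infty x_-$, which is defined on $\BP^1 \setminus 0$, extends to a global section of $E_{-w\mu}$.
\end{proof}

\begin{lemma}
\label{lem:bound}
Suppose that a $G$--bundle of type $\mu$ on $\BP^1$ has a stable connection, whose poles are bounded by an effective divisor of degree $d \geq 1$. Then $\alpha(\mu) \leq d-2$ for every simple root $\alpha$. In particular:
\begin{equation}
\label{eqn:bound}
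\|w\mu\| \leq d \, c_G \qquad \text{for all } w \in W
\end{equation}
where $c_G$ is twice the sum of the heights of the positive roots.
\end{lemma}

\begin{proof} Consider the reduction to $T$ given by \eqref{eqn:type}. For any positive root $\beta$, the component of the connection form along $-\beta$ is a global section of $\CO(d-2-\beta(\mu))$. If $\alpha(\mu) > d-2$, this component vanishes whenever $\alpha$ occurs in $\beta$. The connection then preserves the induced reduction to the maximal parabolic subgroup $P \supset B$ associated to $\alpha$. But $\deg \ad E_P$ is the sum of $\beta(\mu)$ over these same roots $\beta$. It is non-negative, which contradicts stability.
\end{proof}

\section{Systems with prescribed monodromy}
\label{sec:existence}

\subsection{}

A modification \eqref{eqn:shift} may increase the order of the pole, since it may violate \eqref{eqn:admissible}. However, the bound \eqref{eqn:bound} does not depend on the exponents, so we can leave room for the modification in advance. The following statement holds in any genus.

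\begin{proposition}
\label{prop:room}
Suppose that $\rho$ is stabilizable, and let $c \geq 0$. There exist exponents $S_1,\dots,S_n$, and a maximal torus $T$ with $S_1 \in \ft$, with the following property. For every $\nu \in X_*(T)$ with $\|\nu\| \leq c$, the element $S_1+\nu$ is an exponent of $g_1$, and the connection on $E(S_1+\nu,S_2,\dots,S_n)$ is stable.
\end{proposition}

\begin{proof} Let $\lambda_1,\dots,\lambda_n$ be as in Definition \ref{def:stabilizable}. Choose a Borel subgroup $B_j \subset P(\lambda_j)$ containing $g_j$, and a maximal torus $T_j \subset B_j$ containing the semisimple part $s_j$ of $g_j$. Conjugating $\lambda_j$ by $P(\lambda_j)$ does not affect \eqref{eqn:stabilizable}, so we may assume that $\lambda_j \in X_*(T_j)$. It is then dominant for $B_j$.

Pick $S_j^0 \in \ft_j$ with $\exp(2\pi i S_j^0) = s_j$, such that $\re \alpha(S_j^0) \geq c$ for all positive roots $\alpha$. Set $T = T_1$ and:
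$$
S_j = S_j^0 + k \lambda_j
$$
for a positive integer $k$. By \eqref{eqn:admissible}, all the $S_j$ are exponents, and so is $S_1+\nu$ if $\|\nu\| \leq c$. The left-hand side of \eqref{eqn:stabilizable} is an integer, hence at most $-1$. Thus \eqref{eqn:degree} and \eqref{eqn:lipschitz} show that every proper invariant parabolic reduction of $E(S_1+\nu,S_2,\dots,S_n)$ has degree at most:
$$
- k + c + \sum_{j=1}^n \|\re S_j^0\|
$$
This is negative for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}] Suppose that $\rho$ is stabilizable, and place $p_1$ at $0$. Apply Proposition \ref{prop:room} with $c = n c_G$, and let $\mu$ be the type of $E = E(S_1,\dots,S_n)$. Proposition \ref{prop:hecke} gives $\nu = -w\mu$ such that $E_\nu$ is trivial. Since the connection on $E$ is stable, Lemma \ref{lem:bound} gives $\|\nu\| \leq c$. By \eqref{eqn:shift}, the connection on the trivial bundle $E_\nu$ is therefore logarithmic and stable. In other words, it is an irreducible Fuchsian system. \\

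\noindent Conversely, write an irreducible Fuchsian system as $E(S_1,\dots,S_n)$. The definition of an exponent implies that $g_j \in P(\re S_j)$. By stability and Lemma \ref{lem:degree}:
$$
\sum_{j=1}^n \wt(P,\re S_j) \leq -1
$$
for all proper $P$ containing the image of $\rho$. In a Cartan subalgebra containing $S_j$, the real cocharacters $\xi$ with $P(\xi) = P(\re S_j)$ form a relatively open rational cone. Choose a rational point $\xi_j$ of this cone with $\|\xi_j - \re S_j\| < 1/n$. Then $\sum_j \wt(P,\xi_j) < 0$ by \eqref{eqn:lipschitz}, and multiplying by a common denominator yields \eqref{eqn:stabilizable}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}] Suppose that the Zariski closure of the image is reductive, and let $L \subset G$ be a minimal Levi subgroup containing it. A reductive subgroup of a parabolic subgroup lies in one of its Levi factors (\cite{Mo}). Hence $\rho$ is irreducible as a homomorphism to $L$, and we may apply Theorem \ref{thm:main} to $L$.

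Now suppose that $g_1$ is semisimple, and choose any exponents, with $S_1 \in \ft$. Condition \eqref{eqn:admissible} at $p_1$ is empty, so all the modifications \eqref{eqn:shift} are logarithmic. One of them is trivial by Proposition \ref{prop:hecke}.
\end{proof}

\subsection{}

Since Lemma \ref{lem:bound} allows poles of any order, the method also applies to irregular singularities. For $GL_r$, the following result is due to Bolibruch \cite{Bo3}.

\begin{corollary}
Let $\omega$ be a germ at $t=0$ of a $\fg$--valued form, with a pole of order at most $k+1$, where $k \geq 0$. Suppose that no holomorphic gauge transformation takes $\omega$ into a proper parabolic subalgebra. Then $\omega$ is holomorphically gauge equivalent to:
$$
(A_0 + A_1 t + \dots + A_k t^k) \frac {dt}{t^{k+1}}, \qquad A_0,\dots,A_k \in \fg
$$
\end{corollary}

\begin{proof} Extend the connection to $\BC$ by gluing it to the flat bundle on $\BC^*$ with the same monodromy. Extend it to $\infty$ by an exponent $S \in \ft$ as in Subsection \ref{sub:exponents}, with $\re \alpha(S) \geq (k+2)c_G$ for all positive roots $\alpha$. The result has no proper invariant parabolic reduction, so it is stable. By Proposition \ref{prop:hecke} and Lemma \ref{lem:bound}, it becomes trivial after a modification at $\infty$ with $\|\nu\| \leq (k+2)c_G$, and the pole at $\infty$ remains logarithmic. In a global trivialization, the connection has the required form.
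\end{proof}

\section{Obstructions}
\label{sec:obstructions}

\subsection{}

Consider a flat $G$--bundle on a punctured disc. Parallel transport around the circle through $t$ defines a flat automorphism $M(t)$ of the bundle. The logarithm of its unipotent part, divided by $2\pi i$, is a flat section $N(t)$ of the adjoint bundle. Both of our obstructions rest on the following standard fact (compare \cite[II.1.17]{Del}).

\begin{lemma}
\label{lem:holomorphic}
In any logarithmic extension, $M(t)$ and $N(t)$ are holomorphic at $t=0$. Moreover, $M(0) = \exp(2\pi i R)$, where $R$ is the residue.
\end{lemma}

\begin{proof} Let $\omega = A(t) \, dt/t$. Then $M(t)$ is the value at $\theta = 2\pi$ of the solution of $\partial_\theta Y = i A(te^{i\theta}) Y$ with $Y(0) = 1$. This equation depends holomorphically on $t$, including at $t=0$. In a faithful representation, the matrices $M(t)$ with $t \neq 0$ are all conjugate, so $N(t)$ is a fixed polynomial in $M(t)$.
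\end{proof}

\begin{proposition}
\label{prop:component}
Let $n \geq 2$. If the center $Z(G)$ is disconnected, or if $\fg$ has a simple factor which is not of type $A$, then some $\rho$ with abelian image is not Fuchsian.
\end{proposition}

\begin{proof} We first choose $s \in T \setminus Z(G)^\circ$ such that $H = Z_G(s)^\circ$ has the same semisimple rank as $G$. In the first case, take $s$ central. In the second case, some simple root $\alpha$ occurs with coefficient $m \geq 2$ in the highest root of its factor. Take $s$ with $\alpha(s) = e^{2\pi i/m}$, on which all other simple roots are trivial. The roots of $H$ then include these other simple roots and the highest root.

Let $e$ be a regular nilpotent element of $\fh$. We claim that $s \notin Z_G(e)^\circ$. Otherwise, $s$ would lie in a torus that centralizes $e$. This torus would be contained in $H$, and hence in $Z(H)^\circ = Z(G)^\circ$, contrary to the choice of $s$. Now define $\rho$ by:
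$$
g_1 = s \exp(e), \qquad g_2 = \dots = g_{n-1} = \exp(e), \qquad g_n = s^{-1} \exp((1-n)e)
$$
Suppose that $\rho$ is the monodromy of a Fuchsian system, with respect to a solution $Y$ equal to 1 at the base point. Since $\rho$ fixes $e$, the function $\Ad_Y(e)$ is single valued. Near each $p_j$ it is a non-zero multiple of $N(t)$. By Lemma \ref{lem:holomorphic}, it is holomorphic on $\BP^1$, and so it is constant. Therefore, $Y$ takes values in $Z_G(e)^\circ$ along every path. It follows that $g_1 \in Z_G(e)^\circ$, and thus $s \in Z_G(e)^\circ$, a contradiction.
\end{proof}

\begin{proposition}
\label{prop:rigid}
Let $\fg$ be simple. Suppose that the monodromy of a Fuchsian system lies in a proper parabolic subgroup $P$, and that all the $g_j$ are regular unipotent. Then all the residues are nilpotent.
\end{proposition}

\begin{proof} Fix $T \subset B \subset P$, and work near $p_j$. For $t \neq 0$, the regular nilpotent element $N(t)$ lies in a unique Borel subalgebra, which depends algebraically on $N(t)$. Since $N(t)$ is holomorphic and $G/B$ is projective, this family of Borel subalgebras extends to $t=0$. Choose a local trivialization in which it is constant and equal to $\fb$. The family is flat, so $\omega$ takes values in $\fb$. Let $\omega_\ft$ be the projection of $\omega$ to $\ft$, and let $R_j \in \ft$ be its residue.

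For any simple root $\alpha$, the component $N_\alpha(t)$ is holomorphic and not identically zero. The equation $dN = [\omega,N]$ gives $dN_\alpha = \alpha(\omega_\ft) N_\alpha$, and so:
\begin{equation}
\label{eqn:dominant}
\alpha(R_j) = \text{ord}_{t=0} \, N_\alpha \geq 0
\end{equation}
A parabolic subgroup containing a regular unipotent element contains its Borel subgroup. Hence the flat reduction $E_P$ is constant in our local trivialization, and in particular it extends across $p_j$. If $\chi$ denotes the sum of the roots in the nilradical of $\fp$, then:
$$
\sum_{j=1}^n \chi(R_j) = \deg \ad E_P \leq 0
$$
because $E$ is trivial. The highest root is one of the summands of $\chi$, so every simple root occurs in $\chi$ with a positive coefficient. By \eqref{eqn:dominant}, all the $R_j$ vanish.
\end{proof}

\begin{proposition}
\label{prop:examples}
Let $\fg$ be simple and $n \geq 2$. If \eqref{eqn:range} fails, then some $\rho$ with all $g_j$ regular unipotent is not Fuchsian.
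\end{proposition}

\begin{proof} For a non-empty proper subset $I$ of the simple roots, let $(e,h,f)$ be a principal $\mathfrak{sl}_2$--triple of the corresponding Levi subalgebra, with $h \in \ft$ and $f = \sum_{\alpha \in I} f_\alpha$. We choose $I$ and an integer $k$ such that:
$$
1 \leq k \leq n-2 \qquad \text{and} \qquad \mu := \frac {kh}2 \in X_*(T)
$$
This is possible in each of the cases where \eqref{eqn:range} fails:
\begin{itemize}
\item if $\ell \geq 2$ and $n \geq 4$, let $I$ consist of one root, and take $k=2$;
\item if $\ell \geq 3$ and $n=3$, let $I = \{\alpha,\alpha'\}$ have type $A_2$, and take $k=1$, so that $\mu$ is the sum of the two coroots;
\item if $G = SO_5$ and $n=3$, let $I$ consist of the short simple root, whose coroot is divisible by 2, and take $k=1$.
\end{itemize}
Note that $\alpha(\mu) = k$ for $\alpha \in I$, while $\beta(\mu) \leq 0$ for simple roots $\beta \notin I$.

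Place $p_1$ at $0$, and let $E$ be the bundle glued by \eqref{eqn:type} from this (non-dominant) $\mu$. Let $\nabla_0$ be the connection for which $\sigma_\infty$ is flat. Its residue at $p_j$ is $a_j h$, with $a_1 = k/2$ and $a_j=0$ for $j>1$. Consider:
$$
\nabla = \nabla_0 - \Big( b \, e + c \, f + \sum_{\beta \notin I} c_\beta f_\beta \Big)
$$
where $b$, $c$, $c_\beta$ are global sections of $\Omega^1(D)$ twisted by $\CO(k)$, $\CO(-k)$, $\CO(-\beta(\mu))$, respectively. The line bundles of which $c$ and $c_\beta$ are sections have non-negative degree, so we may choose these sections to have non-zero residues at all points of $D$. The line bundle of which $b$ is a section has degree at least $n-1$, so the residues of $b$ may be prescribed arbitrarily. We choose them so that each element:
$$
a_j h + (\text{Res}_{p_j} b) \, e + (\text{Res}_{p_j} c) \, f
$$
is nilpotent.

The connection $\nabla$ reduces to the parabolic subgroup $P \supset TU^-$ associated to $I$. Its residues lie in $\fp$ and have nilpotent Levi components, so they are nilpotent. They are also regular, by the last fact recalled in Subsection \ref{sub:not}. Lemma \ref{lem:holomorphic} shows that the closure of the conjugacy class of $g_j$ contains a regular unipotent element, so $g_j$ is itself regular unipotent.

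Suppose that the monodromy $\rho$ of $\nabla$ comes from a Fuchsian system. Its residues are nilpotent by Proposition \ref{prop:rigid}. But a flat vector bundle has at most one logarithmic extension with nilpotent residues (\cite[II.5]{Del}). Therefore, $\ad E$ is trivial. This is absurd, since it has $\CO(k)$ as a direct summand.
\end{proof}

\section{Groups of small rank}
\label{sec:small}

\subsection{}

We will now prove the positive half of Theorem \ref{thm:exp}. If $n=2$, take $D = \{0,\infty\}$ and $\omega = A \, dt/t$, where $g_1 = \exp(2\pi i A)$. The remaining cases are:
\begin{equation}
\label{eqn:list}
G \in \{SL_2, PGL_2\}, \qquad \text{or} \qquad n = 3 \ \text{ and } \ G \in \{SL_3, PGL_3, Sp_4, G_2\}
\end{equation}
Fix $T \subset B$ and root vectors $e_\beta$. For $Sp_4$, the simple roots are $\e_1-\e_2$ and $2\e_2$, and we use $\e_1,\e_2$ as coordinates on $\ft$. We write $\fa$ for the abelian ideal of $\fb$ with roots $2\e_1$, $\e_1+\e_2$, $2\e_2$. As a module for the Levi subgroup $GL_2$, it is the space of binary quadratic forms.

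\begin{lemma}
\label{lem:forms}
Let $G$ be as in \eqref{eqn:list}, and suppose that $g \in B \cap \exp(\fg)$ is neither semisimple nor unipotent. Then $G$ has rank 2, and $g$ is $B$--conjugate to $s \exp(2\pi i N)$, where one of the following holds:
\begin{itemize}
\item[(R)] $N = e_\beta$ for a positive root $\beta$, and $s \in (\ker \beta)^\circ$;
\item[(X)] $G = Sp_4$, $s=-1$ and $N = e_{\e_1+\e_2} + e_{2\e_2}$.
\end{itemize}
\end{lemma}

\begin{proof} We may assume that $s \in T$. Let $H = Z_G(s)^\circ$, so that $N \in \fn \cap \fh$. The Jordan decomposition of a logarithm of $g$ shows that $s$ lies in a torus $T'$ which centralizes $N$. This torus is non-trivial and contained in $H$. Since a maximal torus of $G$ centralizes no non-zero nilpotent element, $G$ has rank 2 and $T'$ is a maximal torus of $Z_H(N)$. Moreover, if $H$ is semisimple, then $N$ is not regular in $\fh$.

As $s \neq 1$, the root system of $H$ is $A_1$, $A_1 \times A_1$, $A_2$ or $C_2$, and the last case occurs only for $s = -1 \in Sp_4$. In the first two cases, $N$ is a multiple of a root vector. In type $A_2$, one of the two simple components of $N$ vanishes. If the other does not, we can remove the highest component by conjugating with a positive root subgroup. In either event, we obtain a root vector.

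In type $C_2$, suppose first that $\e_1-\e_2$ occurs in $N$. Then $2\e_2$ does not, so the rest of $N$ lies in $[e_{\e_1-\e_2},\fa]$ and can be removed by conjugating with $\exp(\fa)$. Otherwise $N \in \fa$. The non-zero $B$--orbits in $\fa$ are those of the three root vectors and that of the element in (X).

Finally, if $N = e_\beta$, then $(\ker \beta)^\circ$ is a maximal torus of $Z_H(N)$. It is thus conjugate to $T'$ in $H$, and so it contains the central element $s$ of $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}] By Proposition \ref{prop:examples}, it remains to show that $\rho$ is Fuchsian in the cases \eqref{eqn:list}, provided that all $g_j \in \exp(\fg)$. By Theorem \ref{thm:main} and Corollary \ref{cor:main}, we may assume that $\rho$ is not irreducible and that no $g_j$ is semisimple. Let $P \neq G$ be minimal among the parabolic subgroups containing the image of $\rho$. After conjugation, $P \supset B$. \\

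\noindent Near each puncture, choose the flat section $y$ of \eqref{eqn:frame} inside the flat $P$--reduction, in such a way that its monodromy $s_j \exp(2\pi i N_j)$ either lies in $U$ or has one of the forms in Lemma \ref{lem:forms}. Any exponents $S_j \in \ft$ then define a $P$--bundle with a logarithmic connection. The line bundle associated to a character $\chi$ of $P$ has degree:
\begin{equation}
\label{eqn:sigma}
\chi(\Sigma) \in \BZ, \qquad \text{where} \quad \Sigma = S_1 + \dots + S_n
\end{equation}
We claim that if all these degrees vanish, then the $P$--bundle is trivial. Since $H^1(\BP^1,\CO) = 0$, it suffices to show that the induced bundle for the Levi quotient $L$ is trivial. This is clear if $P=B$. Otherwise $G$ has rank 2, $n=3$, and $L$ has a single positive root $\alpha$. The type $\mu$ of the $L$--bundle is killed by all characters of $L$, so it lies in $\BQ \alpha^\vee \cap X_*(T)$. For the four groups of rank 2 in \eqref{eqn:list}, the coroots are primitive in $X_*(T)$. Hence $\mu \in \BZ \alpha^\vee$, and $\alpha(\mu)$ is even. By the minimality of $P$, the $L$--connection is stable, so Lemma \ref{lem:bound} gives $0 \leq \alpha(\mu) \leq 1$. Thus $\mu=0$, as claimed. \\

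\noindent It remains to choose exponents for which \eqref{eqn:sigma} vanishes. We start as follows, and attach a root $\beta_j$ to each puncture with $s_j \neq 1$.
\begin{itemize}
\item If $s_j=1$, take $S_j=0$.
\item In case (R), let $\beta_j = \beta$ and take $S_j$ with $\beta_j(S_j)=0$. By \eqref{eqn:admissible}, we may add to $S_j$ any $\nu \in X_*(T)$ with $\beta_j(\nu) \geq 0$.
\item In case (X), let $\beta_j = \e_1+\e_2$ and take $S_j = (-\frac 12, \frac 12)$, so again $\beta_j(S_j)=0$. For any $\nu \in X_*(T)$, we may add $\nu + (0,m)$ to $S_j$ once the integer $m$ is large enough.
\end{itemize}
If all $s_j = 1$, then $\Sigma=0$ and we are done. This covers the groups of rank 1, so from now on $G$ has rank 2 and $n=3$. \\

\noindent Suppose that $P$ is maximal. Its character group is generated by an element $\chi$ which maps $X_*(T)$ onto $\BZ$ and kills $\alpha^\vee$. If all the $\beta_j$ are proportional to $\chi$, then $\chi(\Sigma)=0$ already. Otherwise, choose $\beta_j$ not proportional to $\chi$, and $\nu \in X_*(T)$ with $\chi(\nu) = -\chi(\Sigma)$. In case (R), we have $\beta_j(\alpha^\vee) \neq 0$, so we may add $\nu + m\alpha^\vee$ to $S_j$ for a suitable $m \in \BZ$. In case (X), we must have $\chi = \pm \e_1$, and we add $\nu + (0,m)$ to $S_j$. Either way, the new degree is zero. \\

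\noindent Suppose that $P=B$. Then $s_1s_2s_3=1$ and $\Sigma \in X_*(T)$. We can make $\Sigma$ vanish in each of the following situations.
\begin{enumerate}
\item Two punctures of type (R) have roots $\beta_j \neq \beta_k$. Choose $\nu \in X_*(T)$ with $\beta_j(\nu) > 0 > \beta_k(\nu)$. For large $m$, add $m\nu - \Sigma$ to $S_j$ and $-m\nu$ to $S_k$.
\item All the roots $\beta_j$ are equal, and some puncture has type (R). Then $\beta_j(\Sigma)=0$, and we subtract $\Sigma$ from the exponent at that puncture.
\item One puncture has type (X), and another has type (R) with root $\e_1-\e_2$. For large $m$, add $(0,m)-\Sigma$ at the first and $(0,-m)$ at the second.
\end{enumerate}
If no puncture has type (X), then (1) or (2) applies. Suppose that exactly one does, and that (1) does not apply. The punctures of type (R) then share a root $\beta$, and the product of their $s_j$ is $-1$. Hence $-1 \in (\ker \beta)^\circ$, which forces $\beta = \e_1 \pm \e_2$. Thus (2) or (3) applies.

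Finally, suppose that two punctures have type (X). The third one is then unipotent, and the image of $\rho$ lies in $\pm \exp(\fa)$. The corresponding two elements of $\fa$ are non-degenerate quadratic forms. Conjugate $\rho$ by an element of $GL_2$ which takes the first of them to $e_{\e_1+\e_2}$. The image of $\rho$ still lies in $B$, and we are now in situation (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}] By Proposition \ref{prop:component}, we may assume that $Z(G)$ is a torus and that the adjoint group $G_{\text{ad}}$ is a product of groups $PGL_{\ell+1}$. We claim that all homomorphisms to $G$ are Fuchsian if and only if the same holds for $G_{\text{ad}}$.

Since the fundamental group is free, any homomorphism to $G_{\text{ad}}$ lifts to $G$, which proves one implication. For the other, take a Fuchsian system with residues in $[\fg,\fg]$ which realizes the projection of $\rho$ to $G_{\text{ad}}$. After conjugation, its monodromy in $G$ differs from $\rho$ by a homomorphism to the torus $Z(G)$. The latter is Fuchsian, and we add the two systems.

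The exponential map of $PGL_{\ell+1}$ is surjective, so we conclude by applying Theorem \ref{thm:exp} to each factor of $G_{\text{ad}}$.
\end{proof}

\section{Curves of higher genus}
\label{sec:genus}

\subsection{}

Let $G$ be as in Theorem \ref{thm:genus}. A $G$--bundle on $C$ gives a vector bundle $V$ of rank $r$ and degree 0, with a non-degenerate bilinear form, and the $G$--bundle is semistable if $V$ is. We identify subbundles of $V$ with subspaces $F$ of its generic fiber, and define:
$$
\delta(V) = \max_F \ \deg_V F \geq 0
$$
so $V$ is semistable if and only if $\delta(V)=0$. For any vector bundle $V$, the inequality:
$$
\deg_V(F+F') + \deg_V(F \cap F') \geq \deg_V F + \deg_V F'
$$
shows that the subspaces of maximal degree are closed under sums and intersections. In our situation, we also have $\deg_V F^\perp = \deg_V F$. Therefore, if $F$ is the smallest subspace of maximal degree, then $F^\perp$ is the largest one. \\

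\noindent A section $\sigma$ of the $G$--bundle near $p$ gives a frame of $V$ which consists of weight vectors for $T$. We denote them by $v_{\pm 1},\dots,v_{\pm \ell}$, together with $v_0$ if $r$ is odd, so that $(v_a,v_b) \neq 0$ if and only if $a+b=0$. For $a \neq 0$, there is a cocharacter whose Hecke modification replaces $v_a, v_{-a}$ by $tv_a, t^{-1}v_{-a}$ and keeps the other vectors. Let us call such a modification \textbf{elementary}. The following result takes the place of Proposition \ref{prop:hecke}.

\begin{proposition}
\label{prop:selfdual}
For any section $\sigma$, the bundle $V$ can be made semistable by at most $\delta(V)$ elementary modifications.
\end{proposition}

\begin{proof} Suppose that $\delta = \delta(V) > 0$. It is enough to find an elementary modification $V''$ with $\delta(V'') < \delta$. Let $F$ be the smallest subspace of degree $\delta$. It is non-zero and isotropic. Choose a local section $x$ of $F$ with $x(p) \neq 0$. Since $x(p)$ is isotropic, it has a non-zero coordinate along some $v_a$ with $a \neq 0$. Let $V''$ be the corresponding elementary modification, and set:
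$$
V' = V \cap V''
$$
This sheaf has colength 1 in both $V$ and $V''$, and $x \notin V'$. Any subspace containing $F$ has degree one less in $V'$ than in $V$. Hence the maximal degree of a subspace in $V'$ is $\delta-1$, and it is attained by $F$.

Assume that some subspace $F''$ has degree at least $\delta$ in $V''$. Then it has degree $\delta-1$ in $V'$, and it has a local section $x'' \in V'' \setminus V'$. Both $F$ and $F''$ have maximal degree in $V'$, and so does $F+F''$. As $F+F''$ contains $F$, its degree in $V$ is $\delta$, which implies that $F+F'' \subset F^\perp$. On the other hand, $tx''$ is a section of $V$ whose value at $p$ is a non-zero multiple of $v_{-a}$. Thus $(x,tx'') \neq 0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus}] If $g_1$ is semisimple, all the modifications \eqref{eqn:shift} are logarithmic, so Proposition \ref{prop:selfdual} suffices. Suppose that $\rho$ is stabilizable, and let $d = |\deg \Omega^1_C(D)|$. We claim that any $G$--bundle with a stable connection, logarithmic along $D$, satisfies:
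\begin{equation}
\label{eqn:delta}
\delta(V) \leq r^2 d
\end{equation}
Let $V_1 \subset V_2 \subset \dots$ be the Harder--Narasimhan filtration of $V$, with slopes $\mu_1 > \mu_2 > \dots$. If $\mu_k > 0$, there are no non-zero maps $V_k \rightarrow V_k^\vee$, so $V_k$ is isotropic. It defines a parabolic reduction whose degree is a positive multiple of $\deg V_k > 0$. By stability, this reduction is not preserved by the connection. The $\CO_C$--linear map:
$$
V_k \longrightarrow V/V_k \otimes \Omega^1_C(D)
$$
induced by the connection is therefore non-zero, and so $\mu_k \leq \mu_{k+1} + d$. It follows that $\mu_1 \leq rd$, which proves \eqref{eqn:delta}.

Choose $c$ such that $\|\nu\| \leq c$ for every $\nu$ obtained by composing at most $r^2d$ elementary modifications, and take $S_1,\dots,S_n$ as in Proposition \ref{prop:room}. By \eqref{eqn:delta} and Proposition \ref{prop:selfdual}, the bundle $E(S_1,\dots,S_n)_\nu$ is semistable for some $\nu$ with $\|\nu\| \leq c$. By \eqref{eqn:shift}, its connection is logarithmic.
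\end{proof}

\end{document}
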